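\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\LIM}{LIM}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Differentiability of the Entropy and the Escape Rate of Random Walks
in Linear Groups and on Hyperbolic Spaces}
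\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how the entropy and the escape rate of a finitely supported random
walk vary with its weights. The entropy is $C^{1,\alpha}$ for every
$\alpha<1$ in any linear group without infinite normal unipotent subgroups,
such as $\SL_d(\Z)$, and in any group with the rapid decay property. The
escape rate of a nonelementary walk on an arbitrary Gromov-hyperbolic space
is $C^2$. This is optimal, even for cocompact actions of a free group, which
answers a question of Gou\"ezel in the negative. Both regularity results
come from the Wiener--Hopf factorization of the simple random walk on $\Z$.
We also obtain a central limit theorem refining the Shannon theorem.
\end{abstract}

\section{Introduction}

Fix a finite subset $F$ of a group $\Gamma$, and let $\cP(F)$ be the open
simplex of probability measures whose support is exactly $F$. Given
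$\mu\in\cP(F)$, take independent elements $g_1,g_2,\dotsc$ with law $\mu$ and
form the random walk $Z_n=g_1\dotsm g_n$. We are interested in two of its
asymptotic invariants.
\begin{itemize}
\item The entropy is $h(\mu)=\lim H(\mu^{*n})/n$, where $H$ is the Shannon
  entropy. By the Shannon theorem~\cite{KV}, it is also the almost sure
  limit of $-\frac1n\log\mu^{*n}(Z_n)$.
\item If $\Gamma$ acts by isometries on a metric space $(X,d)$ with a
  basepoint $o$, the escape rate is $\ell(\mu)=\lim \E\, d(o,Z_no)/n$.
\end{itemize}
The regularity of $h$ and $\ell$ in $\mu$ is a problem put forward by Erschler
and Kaimanovich~\cite{EK}. Gou\"ezel~\cite{G17} proved that both are analytic
when $\Gamma$ is a nonelementary hyperbolic group generated by $F$ as a
semigroup, and $d$ is a word distance. We go beyond this setting in two
directions. For the entropy, we give up negative curvature. For the escape
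rate, we keep negative curvature but allow any space and any nonelementary
action.

\begin{thm}\label{thm:entropy}
Assume one of the following.
\begin{enumerate}
\item[(i)] The set $F$ lies in $\GL_d(K)$ for some field $K$, and the group it
  generates has no infinite normal subgroup made of unipotent matrices.
\item[(ii)] The group $\Gamma$ is finitely generated and has the rapid decay
  property.
\end{enumerate}
Then $h$ is of class $C^{1,\alpha}$ on $\cP(F)$ for every $\alpha<1$. More
precisely, on each compact subset of $\cP(F)$, the gradient of $h$ has modulus
of continuity $O(r\log^2(1/r))$, and
\[
  H(\mu^{*n})=nh(\mu)+O(\log^2n).
\]
In case (ii), and in case (i) for $K=\overline\Q$, one can replace $\log^2$ by
$\log$ in both statements.
\end{thm}

Assumption (i) holds when $F$ generates a Zariski-dense subgroup of a
reductive group, discrete or not, in any characteristic. It covers
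$\SL_d(\Z)$ and all other lattices in linear semisimple Lie groups. Assumption
(ii) holds for hyperbolic groups, mapping class groups, Coxeter groups,
cocompactly cubulated groups and their direct products (see~\cite{Ch}), and it
puts no condition on $F$.

As an illustration, let $F\subset\SL_2(\R)$ have algebraic entries and
generate a Zariski-dense subgroup. The stationary measure on the projective
line has dimension $\min(1,h/2\chi)$ by~\cite{HS}, and the Lyapunov exponent
$\chi>0$ is analytic by~\cite{Pe}. This dimension is therefore locally
Lipschitz in the weights, and $C^1$ wherever it is less than $1$.

A set $F$ of isometries of a Gromov-hyperbolic space is \emph{nonelementary}
if the semigroup it generates contains two loxodromic elements with no common
fixed point at infinity.

\begin{thm}\label{thm:drift}
Let $F$ be a finite nonelementary set of isometries of a Gromov-hyperbolic
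space. Then $\ell$ is of class $C^2$ on $\cP(F)$.
\end{thm}

No properness or acylindricity is assumed. In~\cite[Remark 1.3]{G17},
Gou\"ezel asks whether $\ell$ is analytic for every free cocompact action of a
hyperbolic group on a hyperbolic space. The answer is no, and
Theorem~\ref{thm:drift} gives the exact regularity. On the free group
$\mathbb F_2=\langle a,b\rangle$, let $\mu_p$ give mass $p/2$ to each of
$a^{\pm1}$ and $(1-p)/2$ to each of $b^{\pm1}$.

\begin{thm}\label{thm:sharp}
For any modulus of continuity $\omega$, there is a free, proper, cocompact
isometric action of $\mathbb F_2$ on a proper geodesic hyperbolic space such
that the second derivative of $p\mapsto\ell(\mu_p)$ has modulus $O(\omega)$ on
no open subinterval of $(0,1)$. In particular, $\ell$ can be nowhere analytic
along this segment.
\end{thm}

The closest earlier results are the following.
\begin{itemize}
\item In hyperbolic groups, before~\cite{G17}, continuity was proved
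  in~\cite{EK}, Lipschitz regularity by Ledrappier~\cite{L13}, and $C^1$
  regularity by Mathieu~\cite{M}.
\item Mathieu and Sisto~\cite{MS} obtain Lipschitz and differentiability
  results for $\ell$ and $h$ in acylindrically hyperbolic groups.
\item On general hyperbolic spaces, continuity and H\"older estimates for
  $\ell$ are given in~\cite{G22,Sa}. Analyticity holds for distances on
  hyperbolic groups whose Busemann and Gromov boundaries agree~\cite{GL}.
\item Silva~\cite{Si} proves that $h$ is continuous on Zariski-dense discrete
  subgroups of $\SL_d(\R)$. To our knowledge, no modulus of continuity was
  known for any lattice in a simple Lie group of higher rank.
\item Anderson-Sackaney, de Laat, Samei and Wiersma~\cite{ADSW} use rapid
  decay to express $h$ through spectral radii.
\end{itemize}
Several of these works allow infinite supports, which we do not consider.

Our proofs use neither boundaries nor transfer operators. We estimate second
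differences directly. To sample the walk driven by $\mu+t\eta$, toss a coin of
bias $t$ at each step, and use $\mu+\eta$ or $\mu-\eta$ accordingly. Now take
a geometric number of \emph{fair} tosses, of order $t^{-2}$, and cut the
sequence where its partial sums are maximal. By the classical Wiener--Hopf
factorization~\cite{GP}, the first piece is exactly a stopped sequence of bias
$t$. The second one, up to one toss and a time reversal, is a stopped sequence
of bias $-t$. Thus the $\mu$-walk is turned into walks driven by
$\mu\pm t\eta$ with only $O(t^2)$ cuts per step. The second difference of an
asymptotic invariant is then of order at most $t^2$ times the cost of one cut.

For the escape rate, the cost of a cut is a Gromov product, which is bounded
on average. This gives $C^{1,1}$ regularity, and an extremal argument on
cross-ratios upgrades it to $C^2$. For the entropy, the cost is the
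information needed to recover an intermediate position from the endpoint. We
show that it is polylogarithmic. In a linear group, the intermediate position
lies near a flat determined by the endpoint, at each place of a suitable
field. This is a quantitative, finite-time form of an idea used by
Ledrappier~\cite{L85} and Kaimanovich~\cite{K} to identify Poisson boundaries.
Over a general field it leaves infinitely many candidates, which we eliminate
with the product formula.

\begin{rmk}
Theorem~\ref{thm:entropy} does not extend to all linear groups. The
lamplighter group $(\Z/2\Z)\wr\Z$ is linear in characteristic $2$. The
switch-walk-switch walk that moves right with probability $p$ leaves uniform
lamps on its range, so its entropy is $|2p-1|\log2$. Nor can the conclusion be
strengthened to analyticity, see Paragraph~\ref{subsec:nonanalytic}. We do not
know whether $h$ is always $C^2$ under (i) or (ii). We prove nothing about the
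escape rate for word distances on higher rank lattices.
\end{rmk}

The same estimate on cuts describes the fluctuations in the Shannon theorem.

\begin{thm}\label{thm:CLT}
Assume (i) or (ii). There is a continuous function
$\sigma:\cP(F)\to[0,\infty)$ such that
$(-\log\mu^{*n}(Z_n)-nh(\mu))/\sqrt n$ converges in law to
$\mathcal N(0,\sigma^2(\mu))$. If $h(\mu)>0$ and $\mu^{*m}(e)>0$ for some
$m\geq1$, then $\sigma(\mu)>0$.
\end{thm}

Section~\ref{sec:prelim} contains the tools common to both invariants.
Theorems~\ref{thm:drift} and~\ref{thm:sharp} are proved in
Section~\ref{sec:escape}, Theorem~\ref{thm:entropy} in
Section~\ref{sec:entropy}, and Theorem~\ref{thm:CLT} in Section~\ref{sec:CLT}.

\section{Preliminaries}\label{sec:prelim}

For small $\kappa>0$, let $\cP_\kappa$ be the set of $\mu\in\cP(F)$ whose
weights are all at least $\kappa$. Constants $C,c>0$ may depend on $F$,
$\kappa$ and the geometric data, but never on the time or on the measures in
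$\cP_\kappa$. The \emph{defect} of a real function $\Phi$ on a monoid is
\[
  \partial\Phi(u,v)=\Phi(u)+\Phi(v)-\Phi(uv).
\]

\subsection{Second differences}

We write $\Delta f(\mu,\eta)=f(\mu+\eta)+f(\mu-\eta)-2f(\mu)$. We will estimate
$\Delta f(\mu,t\eta)$ in the range
\begin{equation}\label{eq:range}
  \mu\in\cP_{2\kappa},\qquad \eta:F\to[-\kappa,\kappa],\quad
  \textstyle\sum_g\eta(g)=0,\qquad 0<t\leq1/2.
\end{equation}
Note that $\mu\pm\eta\in\cP_\kappa$ in this range.

\begin{lem}\label{lem:calculus}
Let $f$ be continuous on $\cP(F)$, and let $a\geq1$. Assume that, for every
$\kappa$, one has $|\Delta f(\mu,t\eta)|\leq Ct^2|\log t|^a$ in the
range~\eqref{eq:range}. Then $f$ is $C^1$, and $\nabla f$ has modulus
$O(r|\log r|^a)$ on compact sets.
\end{lem}
\begin{proof}
Let $f_r$ be the convolution of $f$ with a smooth even mollifier at scale $r$.
The second derivatives of the mollifier are even and have zero integral. Hence,
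locally uniformly, $|f_r-f|\leq Cr^2|\log r|^a$ and
$|\nabla^2f_r|\leq C|\log r|^a$. By interpolation,
$|\nabla(f_r-f_{r/2})|\leq Cr|\log r|^a$. Summing over dyadic scales, we see
that $f$ is $C^1$ and that $|\nabla f-\nabla f_r|\leq Cr|\log r|^a$. For two
points at distance $r$, it remains to use the bound on $\nabla^2f_r$.
\end{proof}

\subsection{The Wiener--Hopf factorization}

A \emph{$t$-sequence} is a sequence of independent signs $\pm1$ with mean $t$.
A \emph{stopped $t$-sequence} is the word formed by its first $\tau$ signs,
where $\tau$ is a stopping time, possibly using independent extra randomness.

\begin{lem}\label{lem:WH}
Let $0<t\leq1/2$, $s=\sqrt{1-t^2}$ and $M=1/(1-s)\geq t^{-2}$. Let $w$ be a
$0$-sequence stopped at an independent time with $\Pb(|w|=n)=(1-s)s^n$, so
that $\E|w|=M-1$. Write $w=uv$, where $u$ is the shortest prefix of maximal
sum. Then:
\begin{enumerate}
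\item The word $u$ has the law of a stopped $t$-sequence, of mean length
  $(M-1/t)/2$.
\item The word $(-1)v$, read from right to left, has the law of a stopped
  $(-t)$-sequence, of mean length $(M+1/t)/2$.
\end{enumerate}
Each of the words $w$, $u$, $(-1)v$ has length $>j$ with probability at most
$e^{-jt^2/2}$.
\end{lem}
\begin{proof}
Put $p=(1+t)/2$, $q=(1-t)/2$ and $\rho=\sqrt{q/p}$. A given word $w$ has
probability $(1-s)(pq)^{|w|/2}$. The map $w\mapsto(u,v)$ is a bijection onto
$\mathcal U\times\mathcal V$. Here $\mathcal U$ is the set of words that end
at their first visit to some level $k\geq0$, and $\mathcal V$ is the set of
words whose partial sums are all $\leq0$. So the laws of $u$ and $v$ are
proportional to $(pq)^{\mathrm{length}/2}$ on $\mathcal U$ and $\mathcal V$.

If $u\in\mathcal U$ has sum $k$, then $(pq)^{|u|/2}$ is $\rho^k$ times the
probability that a $t$-sequence begins with $u$. Since a $t$-sequence reaches
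every level $k\geq0$, the word $u$ is distributed as a $t$-sequence stopped at
an independent level $\mathsf k$, where $\Pb(\mathsf k=k)=(1-\rho)\rho^k$.
Next, reversing $(-1)v$ maps $\mathcal V$ bijectively onto the words that end
at their first visit to some level $-k-1<0$. By the same computation, this
reversed word is a $(-t)$-sequence stopped at level $-\mathsf k-1$.

By Wald's identity, the two mean lengths are $\E\mathsf k/t$ and
$(\E\mathsf k+1)/t$. Their difference is $1/t$ and their sum is $\E|w|+1=M$.
Finally, all three lengths are at most $|w|+1$, and $\Pb(|w|\geq j)=s^j$.
\end{proof}

\subsection{A deviation inequality}\label{subsec:deviation}

We need a deviation inequality in the sense of~\cite{MS}, both for isometries
and for matrices. Schottky sets are the usual tool for such bounds,
see~\cite{BMSS,G22} and, for matrices,~\cite{AMS,Pen}. We give a short proof
which is uniform in the measures and allows a subgroup of finite index.

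Assume that $F$ generates $\Gamma$ as a group. Let $\Gamma^\circ$ be a normal
subgroup of finite index, and $\cR\ni e$ a set of coset representatives. Given
$r_0\in\cR$ and $g_1,g_2,\dotsc\in F$, let $r_i\in\cR$ represent
$r_0g_1\dotsm g_i$, and set
\[
  Y_{i,j}=r_i\,g_{i+1}\dotsm g_j\,r_j^{-1}\in\Gamma^\circ .
\]
Then $Y_{i,j}Y_{j,k}=Y_{i,k}$. Let $\cT\subseteq\Gamma^\circ$ be the set of all
possible values of the $Y_{i,j}$.

Let $N:\Gamma^\circ\to[0,\infty)$ be subadditive, with $N(e)=0$. A finite
family $S$ in $\Gamma^\circ$ is \emph{$(A,B)$-Schottky} if:
\begin{enumerate}
\item[(S1)] For each $x\in\cT$, the proportion of $s\in S$ with
  $\partial N(x,s)>A$ is at most $1/16$, and so is the proportion with
  $\partial N(s,x)>A$.
\item[(S2)] If $s\in S$ and $x,y,sy\in\cT$ satisfy $\partial N(x,s)\leq A$ and
  $\partial N(s,y)\leq A$, then $\partial N(x,sy)\leq B$.
\end{enumerate}

\begin{lem}\label{lem:deviation}
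Assume that, for some $m$, each set $rF^mr^{-1}$ with $r\in\cR$ contains an
$(A,B)$-Schottky family $S_r$. Let the $g_i$ be independent, with possibly
different laws in $\cP_\kappa$. Then, for all $r_0$, $k\leq n$ and $T\geq0$,
\[
  \Pb\bigl(\partial N(Y_{0,k},Y_{k,n})>T\bigr)\leq Ce^{-cT}.
\]
Moreover, $N(Y_{0,n})\geq\min_r\min_{s\in S_r}N(s)-A-B$ with probability at
least $1-Ce^{-cn}$.
\end{lem}
\begin{proof}
Put $D_k=\partial N(Y_{0,k},Y_{k,n})$. Then $|D_{k+1}-D_k|\leq C$ and $D_n=0$.
It therefore suffices to show, when $k+jm\leq n$, that $D_{k'}\leq B$ for some
$k'\in[k,k+jm]$ with probability at least $1-Ce^{-cj}$.

Cut this interval into $j$ blocks of length $m$. Every word of length $m$ has
probability at least $\kappa^m$. So a block starting in the coset $r$ can be
sampled as follows. With probability $\kappa^m$ it is \emph{active}, and its
contribution to $Y$ is a uniform element of $S_r$. Otherwise it follows a
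residual law, which depends on the past only through $r$. Outside an event of
probability $e^{-cj}$, the number $b$ of active blocks is at least
$\kappa^mj/2$.

Condition on the set of active blocks and on all letters outside them. Active
blocks do not change the coset, so their contributions are now independent and
uniform. For an active block with contribution $s$, write $Y_{0,n}=xsy$. Call
the block left-bad if $\partial N(x,s)>A$, and right-bad if
$\partial N(s,y)>A$. Revealing the blocks from left to right, we get from (S1)
that $\lceil b/2\rceil$ given blocks are all left-bad with probability at most
$4^{-b}$. Revealing them from right to left gives the same bound for right-bad
blocks. Hence, with probability at least $1-2\cdot2^b4^{-b}$, some active block
is neither. At its starting time $k'$, (S2) gives $D_{k'}\leq B$.

For such a block we also have $N(xsy)\geq N(x)+N(s)+N(y)-A-B$. Taking $k=0$
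and $j=\lfloor n/m\rfloor$ proves the last statement.
\end{proof}

\section{Regularity of the escape rate}\label{sec:escape}

We work with finite words whose letters are measures in $\cP_\kappa$. Consider
the following properties of a real function $\Phi$ on such words.
\begin{enumerate}
\item[(A1)] $\Phi$ is affine in each letter, and vanishes on the empty word.
\item[(A2)] $\partial\Phi$ is bounded.
\item[(A3)] For each $r$ there is $C_r$ with the following property. Let
  $p,u,q$ be words, and let $I_1,\dotsc,I_m$ be disjoint intervals of length
  $r$ in $u$. If $u_j$ is obtained from $u$ by changing letters in $I_j$, then
  \[
    \sum_j\bigl|\Phi(pu_jq)-\Phi(puq)-\Phi(u_j)+\Phi(u)\bigr|^2\leq C_r.
  \]
\end{enumerate}
Write $\mu^n$ for the word $\mu\dotsm\mu$. Under (A2), the \emph{mean}
$\bar\Phi(\mu)=\lim\Phi(\mu^n)/n$ exists, and
\begin{equation}\label{eq:mean}
  |\Phi(\mu^n)-n\bar\Phi(\mu)|\leq\sup|\partial\Phi|.
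\end{equation}

\begin{thm}\label{thm:abstract}
If $\Phi$ satisfies (A1)--(A3), then $\bar\Phi$ is $C^2$ in the interior of
$\cP_{2\kappa}$.
\end{thm}

We first explain why this applies to the escape rate.

\begin{proof}[Proof of Theorem~\ref{thm:drift}]
Let $X$ be $\delta$-hyperbolic. Take $\Gamma^\circ=\Gamma=\langle F\rangle$
and $N(g)=d(o,go)$, so that $\partial N(x,y)=2(x^{-1}o|yo)_o$ is twice a Gromov
product. We use the following fact (\cite[Appendix A]{BMSS},
\cite[\S3]{G22}). There is $C_0$ such that, for every $D$, some $F^m$ contains
a set $S$ with these properties: $d(o,so)\geq D$ for all $s\in S$; and for all
$z,z'\in X$, each of the inequalities $(z|sz')_o\leq C_0$ and
$(z|s^{-1}z')_o\leq C_0$ holds for a proportion at least $15/16$ of the
$s\in S$.

This gives (S1) with $A=2C_0$. Take $D>2C_0+\delta$. In the situation of (S2),
we have $(so|syo)_o=N(s)-\partial N(s,y)/2>C_0+\delta$, while
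\[
  C_0\geq(x^{-1}o|so)_o\geq\min\bigl((x^{-1}o|syo)_o,(so|syo)_o\bigr)-\delta .
\]
So (S2) holds with $B=2C_0+2\delta$, and Lemma~\ref{lem:deviation} applies.

Set $\Phi(\mu_1\dotsm\mu_n)=\E N(g_1\dotsm g_n)$, where the $g_i$ are
independent with laws $\mu_i$. Then $\bar\Phi=\ell$, (A1) is clear, and (A2)
follows from the lemma. For (A3), sample the word $puq$, and let $x,y,z$ be the
products over its three parts. The variable $W=N(xyz)-N(x)-N(y)-N(z)$ satisfies
$\E W^2\leq C$ by the lemma. Replacing $u$ by $u_j$ multiplies the law by a
density $1+\phi_j$. The $\phi_j$ are centered, independent and bounded by
$\kappa^{-r}$. The $j$-th term in (A3) is $|\E W\phi_j|^2$, so Bessel's
inequality gives (A3). We conclude by Theorem~\ref{thm:abstract}, since
$\kappa$ is arbitrary.
\end{proof}

\subsection{Almost additive functions}

This paragraph proves Theorem~\ref{thm:abstract}.

\begin{lem}\label{lem:C11}
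If $\Phi$ satisfies (A1) and $|\partial\Phi|\leq D$, then
$|\Delta\bar\Phi(\mu,t\eta)|\leq24Dt^2$ in the range~\eqref{eq:range}.
\end{lem}
\begin{proof}
Identify the signs $\pm1$ with the letters $\mu\pm\eta$, and put
$f(t)=\bar\Phi(\mu+t\eta)$. We claim that a stopped $t$-sequence $x$, of
integrable length $\tau$, satisfies
\begin{equation}\label{eq:wald}
  |\E\Phi(x)-f(t)\,\E\tau|\leq3D.
\end{equation}
Indeed, let $\nu=\mu+t\eta$, and let $x_n$ be the prefix of length
$\tau\wedge n$. Cut the first $n$ signs at time $\tau\wedge n$. By (A1) and the
Markov property,
$|\Phi(\nu^n)-\E\Phi(x_n)-\E\Phi(\nu^{n-\tau\wedge n})|\leq D$. Apply
\eqref{eq:mean} twice and let $n\to\infty$, using $|\Phi(x_n)|\leq C\tau$. This
proves~\eqref{eq:wald}. The argument also works with $0$ or $-t$ in place of
$t$, and for words read from right to left.

For the words of Lemma~\ref{lem:WH}, $\Phi(w)$ is within $2D$ of
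$\Phi(u)+\Phi((-1)v)-\Phi(\mu-\eta)$. Hence
\[
  \Bigl|(M-1)f(0)-\frac{M-1/t}{2}f(t)-\frac{M+1/t}{2}f(-t)+\Phi(\mu-\eta)\Bigr|
  \leq11D.
\]
Add the same estimate for $-\eta$. Since
$\Phi(\mu+\eta)+\Phi(\mu-\eta)=2\Phi(\mu)$ is within $2D$ of $2f(0)$, we get
$M|f(t)+f(-t)-2f(0)|\leq24D$.
\end{proof}

We will apply this lemma to the difference between $\Phi$ and a function of
finite range. We must first remove the influence of the two ends of a word. Fix
a letter $\theta\in\cP_\kappa$ and a shift-invariant Banach limit $\LIM$, and
set
\[
  \Psi(w)=\LIM_i\LIM_j\bigl[\Phi(\theta^iw\theta^j)-\Phi(\theta^{i+|w|+j})\bigr].
\]
By (A2) and~\eqref{eq:mean}, the bracket equals
$\Phi(w)-|w|\bar\Phi(\theta)+O(1)$. So $\Psi$ satisfies (A1) and (A2), and
$\bar\Psi=\bar\Phi-\bar\Phi(\theta)$. It also satisfies (A3). Indeed, the
vector whose squared norm appears in (A3) for $\Psi$ is a Banach limit of
differences of two such vectors for $\Phi$, with outer words
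$(\theta^ip,q\theta^j)$ and $(\theta^i,\theta^j)$. Finally, shift invariance
gives
\begin{equation}\label{eq:padding}
  \Psi(\theta w)=\Psi(w\theta)=\Psi(w).
\end{equation}
The interaction of two words $a$ and $c$ across a word $b$ is
\[
  \Xi(a,b,c)=\Psi(ab)+\Psi(bc)-\Psi(abc)-\Psi(b).
\]

\begin{lem}\label{lem:interaction}
The bounded sequence $\xi(L)=\sup\{|\Xi(a,b,c)|:|b|\geq L\}$ tends to $0$.
\end{lem}
\begin{proof}
The idea is to insert in $b$ an almost maximal cross-ratio, to which the
interaction of $a$ and $c$ would add. Set
\[
  [x,x';y,y']=\Psi(xy)-\Psi(x'y)-\Psi(xy')+\Psi(x'y').
\]
The supremum $\Lambda$ of this quantity is finite by (A2). Given $\eps>0$, fix
four words with $[x,x';y,y']\geq\Lambda-\eps$. By~\eqref{eq:padding}, we may
assume $|x|=|x'|$, $|y|=|y'|$ and $r=|xy|\geq1$. Fix $m>16C_r/\eps^2$.

Suppose that $b$ contains more than $3C_{mr}/\eps^2$ disjoint intervals of
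length $mr$. Apply (A3) to $u=b$, with $(p,q)$ equal to $(a,\emptyset)$,
$(\emptyset,c)$ and $(a,c)$. It shows that one of these intervals can be
replaced by $\theta^{mr}$ while changing $\Xi(a,b,c)$ by at most $3\eps$. It
thus suffices to prove $|\Xi(a,b,c)|\leq5\eps$ when $b=b_1\theta^{mr}b_2$.

Apply (A3) to $u=\theta^{mr}$ and $u_j=\theta^{(j-1)r}z\theta^{(m-j)r}$, for
the sixteen choices
\[
  z\in\{xy,x'y,xy',x'y'\},\qquad p\in\{b_1,ab_1\},\qquad q\in\{b_2,b_2c\}.
\]
Here $\Psi(u_j)-\Psi(u)=\Psi(z)$ by~\eqref{eq:padding}. So there is $j$ such
that $|\Psi(pu_jq)-\Psi(puq)-\Psi(z)|\leq\eps$ in all sixteen cases. With
$b'=b_1\theta^{(j-1)r}$ and $b''=\theta^{(m-j)r}b_2$, we obtain
\begin{align*}
  \Lambda&\geq[ab'x,\,b'x';\,yb''c,\,y'b'']\geq-\Xi(a,b,c)+\Lambda-5\eps,\\
  \Lambda&\geq[b'x,\,ab'x';\,yb''c,\,y'b'']\geq\Xi(a,b,c)+\Lambda-5\eps.
  \qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
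Let $\Psi_L(w)=\frac1L\sum_I\Psi(w_I)$, where $I$ ranges over the intervals of
$\Z$ of length $L$, and $w_I$ is the subword in positions $I\cap[1,|w|]$. This
function satisfies (A1) and~\eqref{eq:padding}, and its mean is
$\Psi(\mu^L)/L$.

Let us bound $\partial(\Psi-\Psi_L)(u,v)$. By~\eqref{eq:padding}, we may assume
$|u|,|v|\geq L$. Write $u=x'_jx_j$ and $v=y_jy'_j$ with $|x_j|=j$ and
$|y_j|=L-j$. Only the intervals that straddle the cut contribute to the defect
of $\Psi_L$, so
$\partial\Psi_L(u,v)=\frac1L\sum_{j=1}^{L-1}\partial\Psi(x_j,y_j)$. Moreover,
\[
  \partial\Psi(u,v)-\partial\Psi(x_j,y_j)=\Xi(x'_j,x_j,v)+\Xi(x_j,y_j,y'_j).
\]
Hence $|\partial(\Psi-\Psi_L)|\leq\eps_L:=\frac1L\bigl(C+2\sum_{j<L}\xi(j)\bigr)$.
This tends to $0$ by Lemma~\ref{lem:interaction}.

The function $Q_L(\mu)=\bar\Phi(\theta)+\Psi(\mu^L)/L$ is a polynomial by (A1).
It converges uniformly to $\bar\Phi$ by~\eqref{eq:mean}. Lemma~\ref{lem:C11},
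applied to $\Psi-\Psi_L$, gives
$|\Delta(\bar\Phi-Q_L)(\mu,t\eta)|\leq24\eps_Lt^2$. Subtract these estimates
for $L$ and $L'$, and let $t\to0$. The Hessian of $Q_L-Q_{L'}$ is then
$O(\eps_L+\eps_{L'})$ on $\cP_{2\kappa}$. So $Q_L$ converges in $C^2$ in the
interior of this set.
\end{proof}

\subsection{Optimality}

We prove Theorem~\ref{thm:sharp}. We may assume that $\omega$ is concave and
that $\omega(t)\geq t$. Let $\eps_k=2^{-k-1}$ for $k\geq1$, let $(\theta_k)$ be
dense in $(0,1)$, and let $1\leq R_1<R_2<\dotsb$ be numbers to be chosen.

\emph{The space.} Let $\mathbb T$ be the Cayley tree of $\mathbb F_2$, with
$\chi=1$ on the $a$-edges and $\chi=0$ on the $b$-edges. Let
$Q=\prod_k[0,\eps_k]$, a compact subset of $\ell^1$, and let
$X=\mathbb T\times Q$. A segment in a fiber $\{x\}\times Q$ is given its
$\ell^1$ length. Along $\mathbb T\times\{q\}$, we multiply the length element of
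the tree by
\[
  1-\sum_kq_k(\chi-\theta_k)/R_k\in[1/2,3/2].
\]
The distance $d$ is the infimum of the lengths of finite concatenations of such
segments. It is a length metric, bi-Lipschitz to the product metric. So $X$ is
proper, hence geodesic. It is hyperbolic since it is quasi-isometric to
$\mathbb T$. The action of $\mathbb F_2$ on the first factor is isometric, free,
proper and cocompact.

For a subword $I$ of a reduced word $g$, let $S_k(I)$ be the sum of
$\chi-\theta_k$ over $I$. Set
\[
  V_k(g)=\max\sum_I\bigl(S_k(I)/R_k-2\bigr)\in[0,|g|/R_k],
\]
where the maximum is over all families of disjoint subwords. With $o=(e,0)$, we
claim that
\begin{equation}\label{eq:distance}
  d(o,go)=|g|-\sum_k\eps_kV_k(g).
\end{equation}
Indeed, erasing the backtracking in $\mathbb T$ does not lengthen a path, and
neither does replacing $q$ by its average on each edge. The length then splits
as $|g|$ plus one term for each coordinate $q_k$. This term is the integral over
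$y\in(0,\eps_k)$ of $\sum_I(2-S_k(I)/R_k)$, where $I$ ranges over the components
of $\{q_k>y\}$. Its minimum is $-\eps_kV_k(g)$.

\emph{The escape rate.} The $\mu_p$-walk converges to an infinite reduced word,
whose letters form a Markov chain~\cite{DM}. The transition from $x$ to
$y\neq x^{-1}$ has probability $\nu(y)/(1-\nu(x))$, where $\nu$ is the law of the
first letter, and $\mu_p$ is proportional to $\nu(1-\nu)/(1-2\nu)$. Write
$\nu(a^{\pm1})=s/2$, and let $f$ be the frequency of the letters $a^{\pm1}$ in
this chain. Then
\[
  \frac{f}{1-f}=\frac{s(2-s)}{1-s^2},\qquad
  \frac{p}{1-p}=\frac{s}{1-s}\cdot\frac{f}{1-f}.
\]
So $p\mapsto f$ is an analytic diffeomorphism of $(0,1)$. The escape rate in
$\mathbb T$ is $\ell_0=p(1-s)+(1-p)s$, which is analytic and positive.

For a reduced product $xy$ we have $0\leq V_k(xy)-V_k(x)-V_k(y)\leq2$. So $V_k$
has an almost sure linear growth rate $\psi_k(f)\in[0,1/R_k]$ along the limit
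word. By~\eqref{eq:distance},
\[
  \ell(\mu_p)=\ell_0\cdot(1-\psi(f)),\qquad\text{where }\psi=\sum_k\eps_k\psi_k .
\]
Each $\psi_k$ is $C^2$, by Theorem~\ref{thm:drift} applied to the space built
from the $k$-th coordinate alone.

We claim that there are a neighborhood of $\theta_k$ and a constant $C_k$, both
independent of $R_k$, such that in this neighborhood, for $R_k\geq C_k$,
\begin{equation}\label{eq:corner}
  0\leq\psi_k(f)-(f-\theta_k)_+/R_k\leq C_k/R_k^2 .
\end{equation}
For the lower bound, take the whole word or the empty family. For the upper
bound, we solve the Poisson equation of the Markov chain. This gives a martingale
$(M_i)$ with bounded increments such that
$S_k(I)\leq(f-\theta_k)|I|+M(I)+C$, where $M(I)$ is the increment over $I$. The
bounds are locally uniform in $f$. Let $B_0=0$, and let $B_{i+1}$ be the point of
$[0,R_k]$ closest to $B_i+M_{i+1}-M_i$. Let $U_i$ be the total amount removed at
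the upper endpoint up to time $i$. Then $M(I)\leq R_k+U(I)$. So, if
$R_k\geq C$, the value of $V_k$ on the first $n$ letters is at most
$(n(f-\theta_k)_++U_n)/R_k$. Moreover,
\[
  B_{i+1}^2\leq(B_i+M_{i+1}-M_i)^2-2R_k(U_{i+1}-U_i).
\]
Taking expectations and summing gives $\E U_n\leq Cn/R_k$, which
proves~\eqref{eq:corner}.

\emph{The choice of the $R_k$.} Put $t_k=8C_k/R_k$, and consider the third
difference
\[
  T_k\phi=\phi(\theta_k-t_k)-3\phi(\theta_k)+3\phi(\theta_k+t_k)-\phi(\theta_k+2t_k).
\]
If $R_k$ is large, then~\eqref{eq:corner} gives
$T_k\psi_k\geq t_k/R_k-4C_k/R_k^2$. Thus $T_k(\eps_k\psi_k)\geq c_kt_k^2$, where
$c_k=\eps_k/(16C_k)$ does not depend on $R_k$. Choose the $R_k$ one after the
other, so large that
\[
  k\,\omega(t_k)\leq c_k,\qquad
  \Bigl|T_k\sum_{j<k}\eps_j\psi_j\Bigr|\leq\frac{c_kt_k^2}{4},\qquad
  \frac{8}{R_k}\leq\frac{c_{k-1}t_{k-1}^2}{4},
\]
the last condition being omitted for $k=1$. The second condition can be met
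because third differences of $C^2$ functions are $o(t^2)$. The third one, at step
$k+1$, bounds the contribution of all the terms $j>k$ to $T_k\psi$. We get
\[
  T_k\psi\geq c_kt_k^2/2\geq(k/2)\,t_k^2\,\omega(t_k).
\]
Suppose that the second derivative of $\ell(\mu_p)$ had modulus $O(\omega)$ on
some interval. Then so would $\psi''$, on an interval containing infinitely many
$\theta_k$. For these $k$ we would have $T_k\psi=O(t_k^2\omega(t_k))$, a
contradiction. \qed

\section{Differentiability of the entropy}\label{sec:entropy}

The \emph{information} of a word $w=(g_1,\dotsc,g_n)$ with letters in $F$ is
$I_\mu(w)=-\log\mu^{*n}(g_1\dotsm g_n)$. For $\mu\in\cP_\kappa$, we have
$0\leq I_\mu(w)\leq C|w|$ and $0\leq\partial I_\mu(u,v)\leq C|uv|$. Let
$J_{k,m}=\partial I_\mu(u,v)$, where $u$ and $v$ are words of lengths $k$ and $m$
with independent letters of law $\mu$. Thus $e^{-J_{k,m}}$ is the conditional
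probability of the observed value of $Z_k$, given $Z_{k+m}$. For $a\geq1$,
consider the following condition: for every $\kappa$, there is $C$ such that
\begin{equation}\label{eq:L}\tag{$L_a$}
  \Pb(J_{k,m}>C\log^an)\leq Cn^{-4}\qquad
  \text{for all }\mu\in\cP_\kappa,\ n\geq2,\ k,m\leq n.
\end{equation}

\begin{thm}\label{thm:L}
Assumption (i) of Theorem~\ref{thm:entropy} implies $(L_2)$, and it implies
$(L_1)$ if $K=\overline\Q$. Assumption (ii) implies $(L_1)$.
\end{thm}

We postpone the proof, and first deduce the regularity of the entropy.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Assume~\eqref{eq:L}, and write $H_n=H(\mu^{*n})$. Then
$0\leq2H_n-H_{2n}=\E J_{n,n}\leq C\log^an$. Summing over the times $2^jn$ gives
\begin{equation}\label{eq:Hn}
  0\leq H_n-nh(\mu)\leq C\log^a(n+1).
\end{equation}
In particular, $h$ is continuous. Let $J^*_n$ be the maximum of
$\partial I_\mu(u,v)$ over all pairs of consecutive subwords of
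$(g_1,\dotsc,g_n)$. There are at most $n^3$ such pairs, so
\begin{equation}\label{eq:Jstar}
  \E J^*_n\leq C\log^an.
\end{equation}

Take $\mu,\eta,t$ as in~\eqref{eq:range}. Put $\mu_\pm=\mu\pm t\eta$ and
$n=\lceil t^{-3}\rceil$, and write $\approx$ for equality up to $O(|\log t|^a)$.
Take the words of Lemma~\ref{lem:WH}, and replace each sign $\pm1$ by an
independent letter of law $\mu\pm\eta$. We obtain words $w=uv$ and $gv$ with
letters in $F$. The words $w$, $u$ and $gv$ are distributed as stopped sequences
of independent letters of laws $\mu$, $\mu_+$ and $\mu_-$ respectively, the last
one read from right to left. Their lengths $\tau$ satisfy
$\E[\tau;\tau>n]=O(1)$. So~\eqref{eq:Jstar} gives
\begin{equation}\label{eq:cuts}
  \E I_\mu(w)\approx\E I_\mu(u)+\E I_\mu(v),\qquad
  \E I_{\mu_-}(gv)\approx\E I_{\mu_-}(v).
\end{equation}

Let $x$ be one of the three stopped words, $\nu$ the law of its letters, and
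$\tau$ its length. Cut the first $n$ letters of the underlying sequence at time
$\tau\wedge n$. By the Markov property and~\eqref{eq:Jstar},
$H(\nu^{*n})\approx\E I_\nu(x)+\E H(\nu^{*(n-\tau\wedge n)})$.
With~\eqref{eq:Hn}, this yields
\begin{equation}\label{eq:wald2}
  \E I_\nu(x)\approx h(\nu)\,\E\tau .
\end{equation}

It remains to compare informations computed with different measures. Let $y$ be
a prefix, of arbitrary random length, of a sequence of independent letters of law
$\nu$. Let $\mathcal H(y)$ be the Shannon entropy of the pair formed by the length
and the product of $y$. The probability that this pair equals $(j,z)$ is at most
$\nu^{*j}(z)$. Using also Gibbs' inequality against the law
$\Pb(|y|=j)\nu^{*j}(z)$, we get
\[
  \E I_\nu(y)\leq\mathcal H(y)\leq\E I_\nu(y)+H(|y|),\qquad
  H(|y|)\leq1+\log(1+\E|y|).
\]
The same holds for suffixes of sequences that are infinite to the left. The point
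is that $\mathcal H(y)$ depends only on the law of $y$. Now $u$ is such a prefix
both for $\mu$ and for $\mu_+$, and $v$ is such a suffix both for $\mu$ and for
$\mu_-$. Hence $\E I_\mu(u)\approx\E I_{\mu_+}(u)$ and
$\E I_\mu(v)\approx\E I_{\mu_-}(v)$. Together with~\eqref{eq:cuts}
and~\eqref{eq:wald2}, this gives
\[
  Mh(\mu)\approx\frac{M-1/t}{2}\,h(\mu_+)+\frac{M+1/t}{2}\,h(\mu_-).
\]
Adding the same estimate for $-\eta$, we get $M\Delta h(\mu,t\eta)\approx0$. As
$M\geq t^{-2}$, Lemma~\ref{lem:calculus} concludes the proof.
\end{proof}

\subsection{Groups with rapid decay}

The rapid decay property states that
$\norm{f*\phi}_2\leq C(1+r)^C\norm f_2\norm\phi_2$ whenever $f$ is supported in
the ball of radius $r$ for a word distance. It gives
\[
  \E e^{J_{k,m}/2}=\sum_{x,y}\sqrt{\mu^{*k}(x)\,\mu^{*m}(y)\,\mu^{*(k+m)}(xy)}
  =\Bigl\langle\sqrt{\mu^{*k}}*\sqrt{\mu^{*m}},\sqrt{\mu^{*(k+m)}}\Bigr\rangle
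  \leq C(1+k)^C .
\]
Markov's inequality yields $(L_1)$. This proves Theorem~\ref{thm:L} under
assumption (ii).

\subsection{Linear groups}

We now assume (i), with $\Gamma=\langle F\rangle$. We will show that typical
factorizations are few.

\begin{prop}\label{prop:count}
Assume that $e\in F$. For $\mu\in\cP_\kappa$, $n\geq2$ and $k,m\leq n$, there is
a set $\cG\subseteq\Gamma^2$ with $(\mu^{*k}\otimes\mu^{*m})(\cG)\geq1-Cn^{-6}$
on which the product map is at most $\exp(C\log^an)$-to-one. Here $a=2$, and one
can take $a=1$ if $K=\overline\Q$.
\end{prop}

This implies~\eqref{eq:L} for any $F$. Indeed, $\mu'=(\mu+\delta_e)/2$ satisfies
$\mu'^{*2k}\geq\mu^{*k}/(2k+1)$. So the set $\cG$ given for $\mu'$ and the times
$2k,2m$ has $\mu^{*k}\otimes\mu^{*m}$-measure at least $1-Cn^{-4}$. A pair
$(x,y)$ has probability $e^{-J_{k,m}}\mu^{*(k+m)}(xy)$. Hence the pairs of $\cG$
for which $J_{k,m}>T$ have total mass at most $\exp(C\log^an-T)$.

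\emph{Reduction to a simple group.} Let $\Gamma^\circ$ be the intersection of
$\Gamma$ with the identity component of its Zariski closure over $\overline K$.
The unipotent radical of this component meets $\Gamma$ in a finite group, by (i).
The structure of reductive groups then gives a homomorphism with finite kernel
from $\Gamma^\circ$ to the product of a torus and finitely many adjoint simple
groups. Its image in each simple factor is Zariski-dense.

Let $\Gamma_+$ be the semigroup generated by $F$. It meets every coset of
$\Gamma^\circ$, so we choose $\cR\subseteq\Gamma_+$. We use the notation of
Paragraph~\ref{subsec:deviation}. The Zariski closure of a semigroup is a group,
so $\Gamma^\circ_+=\Gamma_+\cap\Gamma^\circ$ is Zariski-dense in $\Gamma^\circ$.
For $r\in\cR$, pick $b_r\in\Gamma_+$ with $rb_r\in\Gamma^\circ$. The identity
\[
  rwr'^{-1}=(rwb_{r'})(r'b_{r'})^{-1}
\]
shows that $\cT$ is contained in finitely many right translates of
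$\Gamma^\circ_+$. It also shows that $\Gamma^\circ_+$ generates the group
$\Gamma^\circ$, since $\cT$ contains the Schreier generators.

With $r_0=e$, we have $Z_k=Y_{0,k}r_k$. The image of $Y_{0,k}$ in the torus takes
at most $n^C$ values, as it is a product of $k$ elements of a fixed finite subset
of an abelian group. It therefore suffices to prove the following for each simple
factor $G$.
\begin{quote}
$(*)$ There is a set of \emph{good} words in $F^{k+m}$, of probability at least
$1-Cn^{-6}$, such that on the good words with a given product, the image of
$Y_{0,k}$ in $G$ takes at most $\exp(C\log^an)$ values.
\end{quote}
Indeed, we then take for $\cG$ the set of pairs coming from words that are good
for every factor.

\emph{The field.} View $G$ as a split group over the prime field. Let
$\pi:G\to\SL(V)$ be the irreducible representation whose highest weight $\lambda$
is the sum of the positive roots. From now on $d=\dim V$. The group
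$G(\overline K)$ is simple, so $\pi$ is injective on it. By Burnside's theorem,
$\pi(G)$ spans $\End V$. We also write $\pi$ for the induced representation of
$\Gamma^\circ$. As in the proof of the Tits alternative, there are two cases.

Suppose that some element of $\pi(\Gamma^\circ_+)$ has a trace $\tau$ that is
transcendental over the prime field. Replace $K$ by a finitely generated field
such that $\Gamma^\circ$ maps into $G(K)$. Completing $\tau$ to a transcendence
basis, we view $K$ as a finite extension of $k_0(\tau)$. We use the places of $K$
that are trivial on $k_0$. At a pole $v_0$ of $\tau$, the semigroup
$\pi(\Gamma^\circ_+)$ is unbounded.

Otherwise, all these traces are algebraic. Since the trace form is
nondegenerate, the span of $\pi(\Gamma^\circ_+)$ over the algebraic closure of the
prime field is then a form of $\End V$. So $\pi(\Gamma^\circ)$ is conjugate to a
group with algebraic entries. It is infinite and finitely generated, so the
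characteristic is $0$. Replacing the map $\Gamma^\circ\to G$ by one with the same
kernel and Zariski-dense image, we may assume that it takes values in $G(K)$ for a
number field $K$. We use all places of $K$. The infinite semigroup
$\pi(\Gamma^\circ_+)$ is integral outside finitely many places, so it is unbounded
at some place $v_0$.

In both cases the product formula holds. Fix a finite set $\Sigma$ of places,
containing $v_0$ and the archimedean ones, outside which $\pi(\Gamma^\circ)$ is
integral. For $v\in\Sigma$, let $K_v$ be the completion, or $\C$ if $v$ is
archimedean. In a basis of weight vectors, we use the sup norm on $V\otimes K_v$,
or the Hermitian norm over $\C$. Let $N_v(g)=\log\norm{\pi(g)}_v\geq0$.

For $D\geq1$, call a matrix \emph{$D$-small} if it is integral outside $\Sigma$
and has norm at most $e^D$ at every $v\in\Sigma$. Cramer's rule and the product
formula give:
\begin{quote}
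$(\dagger)$ If a $D$-small matrix is a linear combination of linearly independent
$D$-small matrices, then the coefficients have absolute value at most $e^{CD}$ at
$v_0$.
\end{quote}

\begin{lem}\label{lem:matrix}
For $v\in\Sigma$ and any $r_0$, one has
$\Pb(\partial N_v(Y_{0,i},Y_{i,j})>T)\leq Ce^{-cT}$. Moreover,
$\Pb(N_{v_0}(Y_{0,j})\geq cj)\geq c$ for all $j\geq C$.
\end{lem}
\begin{proof}
We omit $\pi$ and $v$ from the notation. If $N$ is bounded on $\Gamma^\circ_+$,
it is bounded on $\cT$ and the first claim is trivial. Otherwise, let
$\sigma_1\geq\dotsb\geq\sigma_d$ be the singular values, which in the
non-archimedean case come from the Smith normal form. Their product is $1$. Let
$p$ be the least index such that $\sigma_p/\sigma_{p+1}$ is unbounded on
$\Gamma^\circ_+$. Then $\sigma_p\geq c\sigma_1$ on $\cT$.

Fix $r\in\cR$. The semigroup $\Gamma_r=r\Gamma^\circ_+r^{-1}\subseteq\cT$ is
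Zariski-dense. It contains $rb_r\Gamma^\circ_+$, so $\sigma_p/\sigma_{p+1}$ is
unbounded on it. As $G$ is an irreducible variety spanning $\End V$, we can choose
inductively $16d^2$ elements $a_i\in\Gamma_r$, any $d^2$ of which form a basis of
$\End V$. Since $\sup_{\norm a\leq1}\norm{xay}=\norm x\norm y$, there is $c>0$
such that, for all matrices $x$ and $y$,
\[
  \norm{xa_iy}\geq c\norm x\norm y\quad\text{for all but at most $d^2-1$ indices }i.
\]
For any $u\in\Gamma_r$, the family $s_i=a_iua_i$ therefore satisfies (S1), with
$A$ independent of $u$.

Given $\eps>0$, take $u$ with $\sigma_p(u)/\sigma_{p+1}(u)$ large. Keeping the
first $p$ singular values of $s=s_i$ then gives a matrix $P$ of rank $p$ with
$\norm P=\norm s$ and $\norm{s-P}\leq\eps\norm s$. Let $x,y$ be as in (S2). Since
$sy\in\cT$, we have $\sigma_p(sy)\geq c_1\norm s\norm y$, with $c_1$ independent
of $u$. So $\sigma_p(Py)\geq(c_1-\eps)\norm P\norm y$. It follows that every
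vector $\zeta$ in the row space of $P$ satisfies
$\norm{\zeta y}\geq(c_1-\eps)\norm\zeta\norm y$. Therefore,
\[
  \norm{xsy}\geq\norm{xPy}-\eps\norm x\norm s\norm y
  \geq\bigl((c_1-\eps)(e^{-A}-\eps)-\eps\bigr)\norm x\norm s\norm y .
\]
For small $\eps$ this gives (S2), with $B$ independent of $u$. Since $e\in F$,
the family lies in $rF^{m_0}r^{-1}$ for all large $m_0$.
Lemma~\ref{lem:deviation} now gives the first claim.

For $v=v_0$, let $\beta_j$ be the infimum of $\E N(Y_{0,j})$ over
$\mu\in\cP_\kappa$ and $r_0\in\cR$. The first claim gives
$\beta_{i+j}\geq\beta_i+\beta_j-C$. The $N(s_i)$ can be made arbitrarily large
with $A$ and $B$ fixed, so $\beta_j\to\infty$ by the last part of
Lemma~\ref{lem:deviation}. Hence $\beta_j\geq cj$ for large $j$. As
$N(Y_{0,j})\leq Cj$, the second claim follows.
\end{proof}

The next lemma places $x$ near a flat determined by $xy$. It is related to the
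diamonds of~\cite{KLP}, but it requires no regularity of $xy$.

\begin{lem}\label{lem:flat}
Let $v\in\Sigma$, $z\in G(K_v)$, $T\geq1$ and $L\geq2$. The set of $x\in G(K_v)$
with $N_v(x)\leq L$ and $\partial N_v(x,x^{-1}z)\leq T$ can be partitioned into at
most $(L+T)^C$ classes, such that $N_v(x^{-1}x')\leq CT$ for $x,x'$ in the same
class.
\end{lem}
\begin{proof}
Let $\mathcal K$ be the group of integral points of $G(K_v)$, or the standard
maximal compact subgroup if $K_v=\C$. Its image under $\pi$ is bounded. We use the
Cartan and Iwasawa decompositions of split groups~\cite[\S8]{St},
\cite[\S4.4]{BT}. Write $z=k_1ak_2$, with $k_i\in\mathcal K$ and $a$ in the split
maximal torus, such that $|\alpha(a)|\geq1$ for all positive roots $\alpha$. Then
$\norm{\pi(z)}\leq C|\lambda(a)|$. Write $x=k_1buk_3$, with $b$ in the torus, $u$
in the negative unipotent subgroup $U^-$, and $k_3\in\mathcal K$.

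Let $e_\lambda$ be the highest weight vector. The corresponding diagonal entry of
$\pi(bu)$ is $\lambda(b)$, and $x^{-1}z=k_3^{-1}u^{-1}b^{-1}ak_2$. Hence
\[
  \norm{\pi(x)}\geq c|\lambda(b)|,\qquad
  \norm{\pi(x^{-1}z)}\geq c\,\norm{\pi(u^{-1})e_\lambda}\,|\lambda(a)|/|\lambda(b)| .
\]
It follows that $\norm{\pi(u^{-1})e_\lambda}\leq Ce^T$.

Since $\lambda$ is regular, the orbit map from the flag variety to $\mathbb P(V)$
is injective. Being proper, it is a finite morphism. The preimage of the affine
chart where the $e_\lambda$-coordinate is nonzero is the big cell $U^-$. So the
entries of $\pi(u^{\pm1})$, as functions on $U^-$, are integral over the algebra
generated by the coordinates of $\pi(u^{-1})e_\lambda$. This gives
$N_v(u^{\pm1})\leq CT$.

The matrix $\pi(b)$ is diagonal, has determinant $1$, and has norm at most
$e^{L+CT}$. We classify $x$ by the integer parts of the logarithms of the absolute
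values of its diagonal entries. For $x,x'$ in one class, $\pi(b^{-1}b')$ is
bounded, and $x^{-1}x'=k_3^{-1}u^{-1}(b^{-1}b')u'k_3'$.
\end{proof}

If $K$ is not a global field, there may be infinitely many small matrices. We will
use the fact that they do not stay small when conjugated by the walk.

\begin{lem}\label{lem:conjugate}
For every $C_1\geq1$ there are $C_2$ and $c>0$ with the following property. Let
$D\geq1$, let $r_0\in\cR$, and let $\gamma\in\Gamma^\circ$ be such that
$\pi(\gamma)$ is $D$-small and different from $1$. Put
$Y=Y_{0,\lceil C_2D\rceil}$. Then $N_{v_0}(Y^{-1}\gamma Y)>C_1D$ with probability
at least $c$.
\end{lem}
\begin{proof}
By Zariski density, there is a finite set $U\subseteq r_0\Gamma^\circ_+r_0^{-1}$
such that the conjugation operators by $\pi(U)$ span the same space as those by
$\pi(G)$. It lies in $r_0F^{m_0}r_0^{-1}$ for some $m_0$. The algebra generated by
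the matrices $\pi(u^{-1}\gamma u)$, $u\in U$, contains all the
$\pi(G)$-conjugates of $\pi(\gamma)$ and their inverses. By simplicity it contains
$\pi(G)$, so it is $\End V$. Hence $\End V$ has a basis made of products of at most
$d^2$ of these matrices. This basis is $CD$-small, so $(\dagger)$ bounds the
coordinates of the elementary matrices $E_{ij}$ in it.

Suppose that $y\in\Gamma^\circ$ satisfies
$N_{v_0}(y^{-1}u^{-1}\gamma uy)\leq C_1D$ for all $u\in U$. Then, at $v_0$,
\[
  \norm{\pi(y)}\leq\norm{\pi(y)}\norm{\pi(y)^{-1}}
  \leq C\max_{i,j}\norm{\pi(y)^{-1}E_{ij}\pi(y)}\leq e^{C'D},
\]
where $C'$ depends on $C_1$ but not on $\gamma$ or $D$.

Now let $y$ be the element obtained by reading the letters in positions
$m_0+1,\dotsc,\lceil C_2D\rceil$, starting from the coset $r_0$. If $C_2$ is
large, Lemma~\ref{lem:matrix} gives $N_{v_0}(y)>C'D$ with probability at least
$c$. In that case, some $u\in U$ satisfies $N_{v_0}((uy)^{-1}\gamma uy)>C_1D$.
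With conditional probability at least $\kappa^{m_0}$, the first $m_0$ letters
spell this $u$, and then $Y=uy$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
We prove $(*)$. We first require of good words that
\begin{equation}\label{eq:good}
  \partial N_v(Y_{0,i},Y_{i,k+m})\leq C_0\log n\qquad
  \text{for all }i\leq k+m\text{ and }v\in\Sigma .
\end{equation}
By Lemma~\ref{lem:matrix}, this has probability at least $1-Cn^{-6}$ if $C_0$ is
large. The product of a word determines $Y_{0,k+m}$. So Lemma~\ref{lem:flat},
applied at all $v\in\Sigma$, sorts the words with a given product that
satisfy~\eqref{eq:good} into at most $n^C$ \emph{classes at time $i$}. For two
words in the same class, $\pi(Y_{0,i}^{-1}Y'_{0,i})$ is $D$-small, where
$D=C\log n\geq1$.

If $K$ is a number field, there are at most $n^C$ matrices that are $D$-small, and
$(*)$ follows with $a=1$. This is always the case when the original entries lie in
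$\overline\Q$.

In general, we proceed as follows. By $(\dagger)$, we can fix $C_1$ such that
$d^2e^{CD}e^D\leq e^{C_1D}$, where $C$ is the constant in $(\dagger)$. Let $C_2$
be given by Lemma~\ref{lem:conjugate}. Put $t_j=k+j\lceil C_2D\rceil$ and
$j_0=\lceil C_3\log n\rceil$, with $C_3$ to be chosen. If $t_{j_0}>k+m$, then
$m\leq C\log^2n$, and $(*)$ is trivial since there are only $|F|^m$ choices for the
last $m$ letters. Otherwise, for $j\leq j_0$, let
\[
  \cS_j=\bigl\{\gamma\in\Gamma^\circ:
  \pi(Y_{t_i,t_j}\gamma Y_{t_i,t_j}^{-1})\text{ is $D$-small for all }
  0\leq i\leq j\bigr\},
\]
and let $W_j$ be the $K$-span of $\pi(\cS_j)$. These depend only on the letters up
to time $t_j$. With $Y=Y_{t_j,t_{j+1}}$, we have $Y\cS_{j+1}Y^{-1}\subseteq\cS_j$.
So $\dim W_j$ is nonincreasing.

Suppose that $\dim W_{j+1}=\dim W_j$. Then $W_j$ has a basis of $D$-small matrices
that remain $D$-small after conjugation by $\pi(Y)$. By $(\dagger)$, every
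$\gamma\in\cS_j$ satisfies $N_{v_0}(Y^{-1}\gamma Y)\leq C_1D$. By
Lemma~\ref{lem:conjugate}, as long as $\pi(\cS_j)\neq\{1\}$, the dimension
therefore drops with conditional probability at least $c$. It can drop at most
$d^2$ times. So, if $C_3$ is large, $\pi(\cS_{j_0})=\{1\}$ with probability at
least $1-Cn^{-6}$. This is our second requirement on good words.

The \emph{type} of a good word with a given product consists of $r_k$, its letters
between times $k$ and $t_{j_0}$, and its classes at times $t_0,\dotsc,t_{j_0}$.
There are at most $\exp(C\log^2n)$ types. For two words of the same type, put
$\gamma_j=Y_{0,t_j}^{-1}Y'_{0,t_j}$. Each $\pi(\gamma_j)$ is $D$-small. Moreover
$\gamma_i=Y_{t_i,t_j}\gamma_jY_{t_i,t_j}^{-1}$, since the intermediate products of
the two words coincide. So $\gamma_{j_0}\in\cS_{j_0}$. This gives
$\pi(\gamma_{j_0})=1$, and then $\pi(\gamma_0)=1$. Thus the type determines
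$\pi(Y_{0,k})$, which proves $(*)$.
\end{proof}

This completes the proof of Theorem~\ref{thm:L}.

\subsection{Failure of analyticity}\label{subsec:nonanalytic}

A product of free groups satisfies both assumptions of
Theorem~\ref{thm:entropy}. The following example adapts the second moment argument
for directed polymers in weak disorder~\cite{Bo}.

\begin{prop}
A product of four free groups has a finite subset $F$, generating it as a group,
such that $h$ is not analytic on $\cP(F)$.
\end{prop}
\begin{proof}
Let $q=17$, and index a basis of each free factor by $\Z/q\Z$. Let $F$ be the set
of quadruples of positive words of length $1$ or $2$. For $0\leq\theta<1$, define
$\mu_\theta$ as follows. The four lengths and the second letters are independent
and uniform. Independently, the four first letters have density $1+\theta\phi$
with respect to the uniform law, where
$\phi(c)=\sum_{\chi\neq1}\chi(c_1+c_2+c_3+c_4)$ is a sum over the nontrivial
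characters of $\Z/q\Z$. As $\theta\to1$, we have
$h(\mu_\theta)\leq H(\mu_\theta)\to4\log2+5\log q<6\log q$. It therefore suffices
to show that $h(\mu_\theta)=6\log q$ for all small $\theta$.

The vector $L_n\in\Z^4$ of the lengths of $Z_n$ is a random walk, strictly
increasing in each coordinate. The total length $|Z_n|$ has mean $6n$, so
$h\leq6\log q$. Let $L'$ be an independent copy of $L$, and let $\iota_n$ be the
number of points common to $\{L_k\}_{k<n}$ and $\{L'_k\}_{k<n}$. We have
\[
  \sum_z\mu_\theta^{*n}(z)^2q^{|z|}
  =\E\bigl[(1+(q-1)\theta^2)^{\iota_n};\,L_n=L'_n\bigr].
\]
To see this, expand the products of the factors $1+\theta\phi$ along both paths,
and average over the letters of $z$. A term survives only if the two selected sets
of points have the same projections on all four axes, with conjugate characters.
By monotonicity, these two sets are then equal.

The probability $\Pb(L_i=L'_j)$ is at most $C(1+i+j)^{-2}$, and also at most
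$C\exp(-c(i-j)^2/(1+i+j))$. So the expected number of common points of the two
infinite paths is finite. These points are renewals, so their number is geometric.
For small $\theta$, the above sum is therefore bounded in $n$. Jensen's inequality
gives $H(\mu_\theta^{*n})\geq6n\log q-C$.
\end{proof}

\section{Central limit theorem}\label{sec:CLT}

We deduce Theorem~\ref{thm:CLT} from~\eqref{eq:L}, following the dyadic
decomposition of Mathieu and Sisto~\cite{MS}. Let $X_n=-\log\mu^{*n}(Z_n)-H_n$. In
view of~\eqref{eq:Hn}, it suffices to study $X_n/\sqrt n$. By~\eqref{eq:L}, we have
$\norm{J_{k,m}}_{L^2}\leq C\log^an$ for $k,m\leq n$.

Cut $[1,n]$ into blocks of length $L\geq2$, the last one possibly shorter, and
merge adjacent blocks two by two until one is left. Then $X_n$ is the sum of the
centered informations of the initial blocks, minus the centered defects of the
merges. At the $j$-th round there are at most $Cn/(2^jL)$ merges, and their defects
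are independent. So the total contribution of the defects has $L^2$ norm at most
\[
  C\sum_{j\geq1}\sqrt{n/(2^jL)}\,\log^a(2^jL)\leq C\sqrt n\,\frac{\log^aL}{\sqrt L}.
\]
Put $\sigma_L=\norm{X_L}_{L^2}/\sqrt L$. It follows that $\sigma_n$ converges to a
limit $\sigma$, with
\begin{equation}\label{eq:sigma}
  |\sigma-\sigma_L|\leq C\log^aL/\sqrt L
\end{equation}
uniformly on $\cP_\kappa$. Each $\sigma_L$ is continuous in $\mu$, hence so is
$\sigma$. Applying the classical central limit theorem to the blocks, and then
letting $L\to\infty$, we get that $X_n/\sqrt n$ converges in law to
$\mathcal N(0,\sigma^2)$.

Finally, assume that $h>0$, $\mu^{*m}(e)>0$ and $\sigma=0$. By~\eqref{eq:sigma}
and~\eqref{eq:Hn}, the variable $\log\mu^{*n}(Z_n)+nh$ is $O(\log^an)$ in $L^2$. So
the set
\[
  A_n=\{g:\mu^{*mn}(g)\geq e^{-mnh-n^{1/8}}\}
\]
has $\mu^{*mn}$-measure tending to $1$. It has at most $e^{mnh+n^{1/8}}$ elements.
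Let $n'=n+\lfloor n^{1/4}\rfloor$. Most of the mass of $\mu^{*mn'}$ is carried by
points of mass at most $e^{-mn'h+n^{1/8}}$, so $\mu^{*mn'}(A_n)\to0$.

On the other hand, write $\mu^{*m}=(1-\beta)\delta_e+\beta\nu$ with $0<\beta<1$
and $\nu$ a probability measure. Then $\mu^{*mn}$ and $\mu^{*mn'}$ are mixtures of
the $\nu^{*j}$, with binomial weights of parameters $(n,\beta)$ and $(n',\beta)$.
Since $n'-n=o(\sqrt n)$, their total variation distance tends to $0$. This
contradiction shows that $\sigma>0$. \qed

\end{document}
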